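\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tH}{\widetilde H}
\newcommand{\sm}{\setminus}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}

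\begin{document}

\title[Homology and Representability]{Homology and the Representability of Aut(M)-Invariant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the countable structures $\M$ for which every $\Aut(\M)$-invariant measure has an Aldous--Hoover--Kallenberg representation. This happens exactly when $\M$ satisfies a de Finetti type independence property and its complexes of partial embeddings have no homology below their top dimension. For $\omega$-categorical $\M$ the homological condition alone is necessary and sufficient. In particular the representation theorem holds for the limit of every free amalgamation class, for the generic partial order and for the rational Urysohn space, and it fails for the dense circular order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The more symmetric a random array is, the fewer ways there are to produce it. For the full symmetric group this principle is made exact by de Finetti's theorem and by its extension to arrays, due to Aldous, Hoover and Kallenberg \cite{Ald81,Hoo79,Kal05}: an exchangeable array can be computed, one entry at a time, from independent noise attached to finite sets. In this paper we find all closed permutation groups for which the same is true.

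\begin{definition}
Let $\M$ be a countable structure. Consider an array $X=(X_{\bar a})$ of random variables, with values in a standard Borel space, indexed by the finite tuples of distinct elements of $\M$. Its distribution is an \textbf{$\Aut(\M)$-invariant measure} if $(X_{g\bar a})_{\bar a}$ has the same distribution as $X$ for all $g\in\Aut(\M)$. The distribution is \textbf{representable} if there are Borel functions $f_p$, one for each $\Aut(\M)$-orbit $p$ of tuples, such that
\[
(X_{\bar a})_{\bar a}\overset{d}{=}\Big(f_{p(\bar a)}\big((\zeta_{\{a_i\colon i\in I\}})_{I\subseteq\{1,\dots,|\bar a|\}}\big)\Big)_{\bar a}.
\]
Here $p(\bar a)$ is the orbit of $\bar a$, and the $\zeta_\tau$, for finite $\tau\subseteq\M$, are independent and uniform on $[0,1]$.
\end{definition}

Invariant random expansions of $\M$ in a countable language are the same thing as such arrays: $X_{\bar a}$ records the new relations that hold on $\bar a$.

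Ackerman \cite{Ack15} proved that all invariant measures are representable when $\M$ is \emph{free}, meaning that every compatible family of types on subsets of a finite set extends to a type on the whole set. Freeness is a strong requirement. It fails for the generic triangle-free graph, for orders and for metric spaces. The condition which replaces it is the following.

\begin{definition}
Let $A,B\subseteq\M$ be finite and disjoint. The simplicial complex $\Sigma(A/B)$ has as its simplices the maps $g|_D$, viewed as subsets of $A\times\M$, where $D\subseteq A$ and $g\in\Aut(\M)$ fixes $B$ pointwise. We call $\M$ \textbf{homologically free} if for all such $A,B$
\[
\tH_k(\Sigma(A/B);\Z)=0\qquad\text{for all }k\le |A|-2 .
\]
\end{definition}

Thus $\Sigma(A/B)$ has dimension $|A|-1$, and for ultrahomogeneous $\M$ it is the complex of partial embeddings of $A$ into $\M$ over $B$. Roughly, in a free structure a cycle can be coned off by a single new point, whereas in a homologically free structure it is a sum of cycles which can be coned off.

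Our main result, Theorem~\ref{main}, says that \emph{every $\Aut(\M)$-invariant measure is representable if and only if $\M$ is dissociated and homologically free}. Dissociation (Definition~\ref{def:diss}) is the conditional independence that underlies de Finetti's theorem. No further assumption is made on $\M$ or on the arity of the measure. When $\M$ is $\omega$-categorical, dissociation follows from homological freeness, and so the criterion is purely combinatorial.

We also give a way to check the criterion. It shows that all invariant measures are representable over limits of free amalgamation classes, over the rational Urysohn space, and over $\omega$-categorical structures with least supports that have a stationary independence relation or an extremely amenable automorphism group (Corollary~\ref{examples}).

\subsection{Connections To Other Work}

The closest results are Ackerman's theorem and the independent theorem of Crane and Towsner \cite{CT18a} for finite languages. Both assume disjoint $n$-amalgamation for all $n$. Without that assumption, Ackerman shows that a given measure is representable exactly when it extends to the free completion of $\M$. Crane and Towsner obtain, from ordinary disjoint amalgamation, a weaker representation in which $X_{\bar a}$ may depend on a whole initial segment of $\M$. Neither result decides whether every invariant measure over the generic triangle-free graph is representable. The case of $(\Q,<)$ is Kallenberg's theorem on contractable arrays \cite[Ch.~7]{Kal05}. Our proof uses none of these theorems.

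For certain structures with definable equivalence relations there are representations with extra noise attached to the classes \cite{AP14,CT18b}. That is a different notion of representability, which we do not consider.

De Finetti's theorem was extended to large classes of permutation groups by Jahel and Tsankov \cite{JT22} and by Tsankov \cite{Tsa24}. Dissociated groups were introduced by Barritault, Jahel and Joseph \cite{BJJ24,BJJ25}. Their independence property is the base case of our induction.

Braunfeld, Jahel and Marimon \cite{BJM24} prove that invariant expansions of small arity, or of slow growth, are exchangeable for many structures that are not free. They also find non-exchangeable invariant expansions of the parity hypergraphs, which are the prototype of the obstruction studied here. Corollary~\ref{exch} extends the small arity case of their results to all free amalgamation classes.

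Two of our tools come from ergodic theory. Sated extensions, and their construction by an energy increment, are due to Austin \cite{Aus15}. The idea that commuting resampling operations force an abelian group structure is familiar from the work of Host and Kra \cite{HK05} and of Candela and Szegedy \cite{CS23}. The complexes $\Sigma(A/B)$ are coset complexes, whose connectivity was studied by Abels and Holz \cite{AH93}.

\subsection{Outline}

Section~\ref{sec:prelim} sets up measure-preserving actions and dissociation. Section~\ref{sec:hom} contains the combinatorics of the complexes $\Sigma(A/B)$.

Section~\ref{sec:sated} is the core of the paper. We pass to a sated extension and prove a hierarchy of conditional independence statements in it by induction. A first failure would produce a random cocycle on some $\Sigma(A/B)$. Homological freeness makes this cocycle a coboundary, and adjoining a random primitive contradicts satedness.

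In Section~\ref{sec:rep} we deduce the main theorem and apply it to examples.

\subsection{Notation}

Throughout, $G=\Aut(\M)$. The letters $A,B,C,D,S,T$ denote finite subsets of $\M$. We write unions by juxtaposition, so that $Bc=B\cup\{c\}$, and we write $A\sm a$ for $A\sm\{a\}$. The pointwise stabilizer of a finite set or tuple $C$ is $G_C$. Two tuples are \textbf{conjugate over $C$} if they lie in one $G_C$-orbit.

All $\sigma$-algebras are taken modulo null sets. We write $f\in\mathcal A$ if $f$ is $\mathcal A$-measurable, and $\mathcal A\ind_{\mathcal C}\mathcal B$ for conditional independence over $\mathcal C$. The circle group $\T$ is written multiplicatively. Homology is reduced and has integer coefficients.

\section{Preliminaries}\label{sec:prelim}

This section fixes the language of group actions in which we will work.

\subsection{Systems}

\begin{definition}
A \textbf{$G_B$-system} is a separable probability space with an action of $G_B$ on its measure algebra, such that the $\sigma$-algebras $\F_C$ of $G_C$-invariant events, for finite $C\supseteq B$, generate. An \textbf{extension} of a system is a system in which it is equivariantly embedded.
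\end{definition}

If $f\in\F_C$, then the translate $gf$ depends only on $g|_C$. For a family $\cK$ of finite sets, and for a finite set $T$, put
\[
\F_\cK=\bigvee_{C\in\cK}\F_C,\qquad \F_{\neg T}=\bigvee_{C\not\supseteq T}\F_C .
\]
The corresponding algebras of an extension $\Omega'$ are denoted by $\F'$.

An invariant array generates a $G$-system in which $X_{\bar a}\in\F_{\bar a}$. Conversely, every $G$-system has a \textbf{generating array}, that is, a $[0,1]$-valued array with $\sigma(Y_{\bar a})=\F_{\bar a}$ and $gY_{\bar a}=Y_{g\bar a}$. To get one, choose a generator for one tuple in each orbit and translate it.

\begin{lemma}\label{coind}
Let $\Omega$ be a $G$-system and let $\Omega'$ be a $G_B$-system extending it. Then $\Omega'$ embeds, $G_B$-equivariantly and over $\Omega$, in a $G$-system extending $\Omega$.
\end{lemma}

\begin{proof}
This is relative coinduction. Take one copy of $\Omega'$ for each coset in $G/G_B$, and write $[g,f]$ for $f\in L^\infty(\Omega')$ in the copy $gG_B$. We identify $[gh,f]=[g,hf]$ for $h\in G_B$, and $[g,f]=gf$ for $f\in L^\infty(\Omega)$. Make the copies conditionally independent over $\Omega$. Then $k[g,f]=[kg,f]$ defines a measure-preserving action of $G$. If $f\in\F'_C$, then $[g,f]$ is $G_{gC}$-invariant, so this is a $G$-system.
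\end{proof}

\subsection{Dissociation}

\begin{definition}\label{def:diss}
The structure $\M$ is \textbf{dissociated} if $\F_C\ind_{\F_{C\cap D}}\F_D$ in every $G$-system and for all $C,D$. It has \textbf{least supports} if $\langle G_C,G_D\rangle=G_{C\cap D}$ for all $C,D$.
\end{definition}

\begin{lemma}\label{supports}\leavevmode
\begin{itemize}
\item[(a)] If $\M$ is dissociated, then it has least supports.
\item[(b)] $\M$ has least supports if and only if every $\Sigma(\{a,b\}/B)$ is connected. In particular, homologically free structures have least supports.
\item[(c)] If $\M$ has least supports, $m\notin S$, and $G$ moves $m$, then $G_S$ moves $m$.
\item[(d)] If $\M$ is $\omega$-categorical and has least supports, then it is dissociated.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V=\langle G_C,G_D\rangle$.

(a) Take i.i.d.\ uniform variables indexed by $G/V$. The one indexed by $V$ is measurable for $\F_C\cap\F_D=\F_{C\cap D}$, so $G_{C\cap D}\le V$.

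(b) The graph $\Sigma(\{a,b\}/B)$ is connected if and only if $\langle G_{Ba},G_{Bb}\rangle=G_B$. Suppose this always holds, and call $S$ a support if $G_S\le V$. Let $a\in C\sm D$. If $S\supseteq C\sm a$ is a support avoiding $a$, and $b\in S\sm C$, then both $(S\sm b)a$ and $S$ are supports, and hence so is $S\sm b$. Starting from $S=D\cup(C\sm a)$, we find that $C\sm a$ is a support. Repeating this shows that $C\cap D$ is a support.

(c) Otherwise $G_m=\langle G_m,G_S\rangle=G$.

(d) Deleting the points fixed by $G$ changes none of the groups $G_C$. For a group without fixed points, having least supports is equivalent to having no algebraicity and weak elimination of imaginaries \cite[\S1.2]{BJJ25}. Oligomorphic groups with these two properties are dissociated by \cite[Prop.~3.2]{JT22}; see also \cite[\S3.1]{BJJ24}.
\end{proof}

The next lemma puts no restriction on the size of the language. Related criteria are given in \cite{BJJ25}.

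\begin{lemma}\label{freediss}
The Fra\"{\i}ss\'e limit of a relational free amalgamation class is dissociated.
\end{lemma}

\begin{proof}
Write $\Pi_C=\E(\cdot\mid\F_C)$. Let $f\in L^2(\F_{Aa})$, $C\supseteq A$ and $a\notin C$. For $a'$ conjugate to $a$ over $A$, let $f(a')$ be the corresponding translate of $f$.

Choose $a_k$ conjugate to $a$ over $C$ and freely amalgamated over $C$ with the first $k$ points of $\M$. Let $\eta\in L^2(\F_D)$ and $g\in G_C$. By ultrahomogeneity, $\langle f(a_k),\eta\rangle$ is eventually constant and eventually equal to $\langle f(a_k),g\eta\rangle$. So $f(a_k)$ has a $G_C$-invariant weak limit, which must be $\Pi_Cf$.

Hence $\langle f(a'),f\rangle=\|\Pi_Cf\|^2$ whenever $a'$ is conjugate to $a$ over $C$ and free from $a$ over $C$. Such an $a'$ has the same two properties over $A$. Thus $\|\Pi_Cf\|=\|\Pi_Af\|$, and so $\Pi_Cf=\Pi_Af$.

Now if $f\in L^2(\F_S)$ and $a\in S\sm D$, we get $\Pi_Df=\Pi_D\Pi_{DS\sm a}f=\Pi_D\Pi_{S\sm a}f$. Iterating gives $\Pi_Df=\Pi_{S\cap D}f$.
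\end{proof}

\section{Homologically Free Structures}\label{sec:hom}

Here we draw the consequences of homological freeness that will be needed later, and then give a sufficient condition for it.

\subsection{Cycles and Boxes}

A vertex $(a,m)$ of $\Sigma(A/B)$ has \textbf{color} $a$ and \textbf{point} $m$. The vertices of a simplex have distinct colors and distinct points. We orient simplices by a fixed ordering of the colors. The group $G_B$ is transitive on the simplices with a given set of colors, and the link of a vertex of color $a$ is a translate of $\Sigma(A\sm a/Ba)$.

We write $x*z$ for the cone on a chain $z$, so that $\partial(x*z)=z-x*\partial z$. A \textbf{top cycle} of $\Sigma(A/B)$ is a cycle of dimension $|A|-1$.

\begin{lemma}\label{links}\leavevmode
\begin{itemize}
\item[(a)] Let $c\notin AB$. If $\tH_{k-1}(\Sigma(A/Bc))=0$, then every $k$-cycle of $\Sigma(Ac/B)$ is homologous to a cycle of $\Sigma(A/B)$.
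\item[(b)] If $\M$ is homologically free and $C\cap AB=\emptyset$, then every top cycle of $\Sigma(A/B)$ is a sum of $G_B$-translates of top cycles of $\Sigma(A/BC)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write the cycle as $z=z_0+\sum_x x*z_x$, where $x$ runs over vertices of color $c$ and $z_0$ avoids this color. Each $z_x$ is a cycle in the link of $x$, so $z_x=\partial w_x$ there. Then $z+\sum_x\partial(x*w_x)=z_0+\sum_xw_x$.

(b) By iteration we may assume $C=\{c\}$. A top cycle $z$ of $\Sigma(A/B)$ bounds a chain $\sum_xx*w_x$ of $\Sigma(Ac/B)$, with $x$ of color $c$. As $z$ avoids this color, $\partial w_x=0$ and $z=\sum_xw_x$.
\end{proof}

A \textbf{box} in $\Sigma(A/B)$ is a subcomplex which is the join of $|A|$ pairs of vertices, one pair of each color. Its $2|A|$ points are distinct. We identify a box with its fundamental cycle, taken with either sign.

\begin{lemma}\label{boxes}
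Let $\M$ be homologically free, let $C\cap AB=\emptyset$, and suppose that $G$ moves every point of $A$. Then every top cycle of $\Sigma(A/B)$ is a sum of $G_B$-translates of boxes in $\Sigma(A/BC)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{links}(b) it is enough to show, for all $B$, that top cycles are sums of boxes. We use induction on $|A|$, the case $|A|=1$ being clear.

Fix $a\in A$. By Lemma~\ref{supports}(c) there is $a'\ne a$ conjugate to $a$ over $B(A\sm a)$. By Lemma~\ref{links}(b) we may assume that our cycle $z$ lies in $\Sigma(A/Ba')$. Write $z=\sum_xx*z_x$ with $x$ of color $a$. Then each $z_x$ is a top cycle of the link of $x$ in $\Sigma(A/Ba')$, and $\sum_xz_x=0$. That link is contained in the link of $x'=(a,a')$ in $\Sigma(A/B)$. So $z=\sum_x(x-x')*z_x$, and by induction each $z_x$ is a sum of boxes.
\end{proof}

\begin{lemma}\label{simply}
If $\M$ is homologically free and $|\Delta|=3$, then $\Sigma=\Sigma(\Delta/B)$ is simply connected.
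\end{lemma}

\begin{proof}
Let $x$ be a vertex with point $m$, and let $\ell$ be an edge loop at $x$. Given a point $m'\ne m$, we can reroute $\ell$ around each vertex with point $m'$ through the link of that vertex, which is connected and does not involve $m'$. So the class of $\ell$ is fixed by $G_{BmS}$ for some finite $S\not\ni m'$. Since $\M$ has least supports, the class is fixed by $G_{Bm}$. Thus the stabilizer of $x$ acts trivially on $\pi_1(\Sigma,x)$.

Any loop is homotopic to one running through a chain of triangles $\Delta_0,\dots,\Delta_k=\Delta_0$, in which consecutive triangles share a vertex. Choose $g_j\in G_B$ with $g_j\Delta_{j-1}=\Delta_j$. It fixes the shared vertex, so the map $\pi_1(\Sigma,\Delta_{j-1})\to\pi_1(\Sigma,\Delta_j)$ which it induces is the change of base point through that vertex. Conjugation by the loop is therefore induced by $g_k\cdots g_1$. This element fixes $\Delta_0$ pointwise, so it acts trivially. Hence $\pi_1(\Sigma)$ is abelian, and it equals $\tH_1(\Sigma)=0$.
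\end{proof}

\subsection{Non-Splitting Extensions}

\begin{definition}
A tuple $\bar w$ is \textbf{non-splitting on $S$ over $B$} if any two tuples from $S$ which are conjugate over $B$ are conjugate over $B\bar w$. We say that $\M$ has \textbf{non-splitting extensions} if, for all $B$ and $S$, every finite tuple is conjugate over $B$ to one which is non-splitting on $S$ over $B$.
\end{definition}

\begin{proposition}\label{nonsplit}
If $\M$ has least supports and non-splitting extensions, then it is homologically free.
\end{proposition}

\begin{proof}
We treat $\Sigma=\Sigma(\Delta/B)$ by induction on $|\Delta|$, for all $B$ at once. Lemma~\ref{supports}(b) covers $|\Delta|\le2$. Let $\Delta=Ac$ with $|A|=n\ge2$. By induction and Lemma~\ref{links}(a), $\tH_k(\Sigma)=0$ for $k\le n-2$, and $N=\tH_{n-1}(\Sigma)$ is generated by top cycles of $\Sigma(A/B)$.

The group $G_B$ acts trivially on $N$. Indeed, the move in the proof of Lemma~\ref{links}(a) removes a given vertex from a cycle and introduces only vertices from its link. So every class has a representative avoiding any given point, and we can apply least supports as in Lemma~\ref{simply}.

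Let $z=\sum_\sigma z_\sigma\sigma$ be a top cycle of $\Sigma(A/B)$. For each proper face $\tau$ of a simplex of $z$, including the empty face, we will choose a chain $h\tau$ in $\Sigma$ with $\partial h\tau=\tau-h\partial\tau$, and a tuple $\bar w_\tau$ listing the points of $h\tau$. We go through the color sets $D\subsetneq A$ in order of size. At each stage let $\bar s_\sigma$ list the points of $\sigma$, followed by the tuples chosen so far for its faces. We maintain two conditions:
\begin{itemize}
\item all the $\bar s_\sigma$ are conjugate over $B$;
\item if $\tau,\tau'$ have the same colors, then an element of $G_B$ carrying $\bar w_\tau$ to $\bar w_{\tau'}$ carries $h\tau$ to $h\tau'$.
\end{itemize}

Consider the stage $D$. For a face $\tau$ with color set $D$, let $\bar b_\tau$ list the points of $\tau$ and the tuples of its proper faces. Fix one such face $\tau_0$, and choose $g_\tau\in G_B$ with $g_\tau\bar b_{\tau_0}=\bar b_\tau$. The cycle $\tau_0-h\partial\tau_0$ has dimension at most $n-2$, so it bounds a chain $h\tau_0$, whose points we list as $\bar w$.

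The tuples $g_\tau^{-1}\bar s_\sigma$, where $\tau=\sigma|_D$, are all conjugate over $B\bar b_{\tau_0}$. After moving $h\tau_0$ by an element of $G_{B\bar b_{\tau_0}}$, we may assume that $\bar w$ is non-splitting over $B\bar b_{\tau_0}$ on the set of their entries. Taking $g_{\tau_0}=1$, put $h\tau=g_\tau h\tau_0$ and $\bar w_\tau=g_\tau\bar w$. Both conditions are preserved.

At the end, the cycles $\sigma-h\partial\sigma$ are $G_B$-translates of each other, so they have one class $\nu\in N$. Since $\partial z=0$, we have $z=\sum_\sigma z_\sigma(\sigma-h\partial\sigma)$ and $\sum_\sigma z_\sigma=0$. Hence $[z]=(\sum_\sigma z_\sigma)\nu=0$.
\end{proof}

\section{Sated Systems}\label{sec:sated}

The aim of this section is to show that, over a dissociated and homologically free structure, every system has an extension with all the conditional independence that a representation requires.

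\subsection{Sated Extensions}

\begin{definition}
A $G$-system $\Omega$ is \textbf{sated} if $\E(f\mid\F'_\cK)=\E(f\mid\F_\cK)$ for every $G$-system $\Omega'$ extending $\Omega$, every finite family $\cK$ of finite sets, and every $f\in L^2(\Omega)$.
\end{definition}

By Lemma~\ref{coind}, the same equality then holds for every $G_B$-system extending $\Omega$, provided that all members of $\cK$ contain $B$.

\begin{proposition}\label{satedexists}
Every $G$-system has a sated extension.
\end{proposition}

\begin{proof}
Build a chain $\Omega_1\subseteq\Omega_2\subseteq\cdots$ together with pairs $(f_j,\cK_j)$, where $f_j\in L^2(\Omega_j)$. Arrange that every pair consisting of a finite family and a member of a fixed countable dense subset of some $L^2(\Omega_i)$ occurs infinitely often. Choose $\Omega_{j+1}$ so that $\|\E(f_j\mid\F_{\cK_j})\|_2$ is within $1/j$ of its supremum over all extensions of $\Omega_j$.

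No extension of the limit system increases any of these norms. Since $\F_\cK\subseteq\F'_\cK$, equality of the norms gives equality of the conditional expectations. Density finishes the proof.
\end{proof}

The following commutation property is what makes sated systems rigid.

\begin{lemma}\label{commute}
Let $\Omega$ be sated and let $\cN$ be a $\sigma$-algebra mapped to itself by $G_T$. Let $\cK$ be a finite family such that each $C\in\cK$ satisfies $C\supseteq T$ or $\F_C\subseteq\cN$. Then $\E(\cdot\mid\cN)$ maps $L^2(\F_\cK)$ into itself.
\end{lemma}

\begin{proof}
Take countably many copies of $\Omega$, conditionally independent over $\cN$, with the diagonal action of $G_T$. This is a $G_T$-system extending the first copy. Embed it in a $G$-system $\Omega'$ by Lemma~\ref{coind}.

Let $f=\prod_{C\in\cK}f_C$ with $f_C\in L^\infty(\F_C)$. Every copy of $f_C$ lies in $\F'_C$: either $G_C\le G_T$, or the copy equals $f_C$. So every copy of $f$ lies in $\F'_\cK$. The averages of these copies converge to $\E(f\mid\cN)$, which therefore lies in $\F'_\cK$, and by satedness in $\F_\cK$. Such products span a dense subspace of $L^2(\F_\cK)$.
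\end{proof}

\subsection{Higher Independence}

For the rest of this section, $\M$ is dissociated and homologically free, and $\Omega$ is a sated $G$-system. We prove the following statement by induction on $n\ge1$:
\begin{equation}\tag{$I_n$}
\F_S\ind_{\bigvee_{t\in T}\F_{S\sm t}}\F_{\neg T}\qquad\text{whenever }T\subseteq S\text{ and }|T|=n.
\end{equation}
Dissociation and martingale convergence give $(I_1)$. Let $n\ge2$, and assume $(I_m)$ for all $m<n$.

Fix $A$ of size $n$, a set $B$ disjoint from $A$, and $c\notin AB$. Put $\Delta=Ac$ and $H=G_B$. For $\sigma$ disjoint from $B$, write
\[
\cE_\sigma=\F_{B\sigma},\qquad\cE_{\partial\sigma}=\bigvee_{v\in\sigma}\cE_{\sigma\sm v}.
\]
For $v\in\Delta$ let
\[
\cR_v=\bigvee_{w\in\Delta\sm v}\cE_{\Delta\sm w},\qquad\cZ_v=\cE_{\Delta\sm v}\cap\cR_v .
\]
The algebra $\F_{\neg T}$ is the increasing limit of $\bigvee_{t\in T}\F_{S'\sm t}$ as $S'$ grows from $S$ one point at a time. So $(I_n)$ follows once we know, for all choices of $A,B,c$, that $\cE_A\ind_{\cE_{\partial A}}\cR_c$. This is trivial if $G$ fixes a point of $\Delta$, so we assume that it fixes none.

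\begin{lemma}\label{kan}
For each $v\in\Delta$:
\begin{itemize}
\item[(a)] $\cE_{\Delta\sm v}\ind_{\cZ_v}\cR_v$;
\item[(b)] $\cZ_v\subseteq\bigvee_{w\ne v}\cZ_w$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $f\in L^2(\cR_v)$. By $(I_1)$, $\E(f\mid\cE_{\Delta\sm v})=\E(f\mid\F_{\neg\{v\}})$. By Lemma~\ref{commute} this lies in $\cR_v$, and hence in $\cZ_v$.

(b) Let $f\in L^2(\cZ_v)$ and $f'=f-\E(f\mid\bigvee_{w\ne v}\cZ_w)$. Then $f'\in\cR_w$ for every $w\in\Delta$. For bounded $g_w\in\cE_{\Delta\sm w}$, part (a) allows us to replace the $g_w$ in $\E(f'\prod_{w\neq v}g_w)$ by $\E(g_w\mid\cZ_w)$, one at a time. So this expectation vanishes. As $f'\in\cR_v$, we get $f'=0$.
\end{proof}

By Lemma~\ref{kan}(a), what remains to be shown is
\begin{equation}\label{goal}
\cZ_c=\cE_{\partial A}.
\end{equation}

\begin{proposition}\label{two}
Equation \eqref{goal} holds if $n=2$.
\end{proposition}

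\begin{proof}
Let $A=\{a,b\}$, and let $Y,y_a,y_b$ be $[0,1]$-valued generators of $\cZ_c,\cZ_b,\cZ_a$ respectively. By Lemma~\ref{kan}(b), each is a function of the other two.

Let $W_a$ be the random probability space given by the conditional law of $y_a$ over $\cE_a$. By dissociation, this is also its conditional law over $\cE_S$ whenever $a\in S$ and $c\notin S$. Define $W_b$ in the same way. Given $Y$, the correspondence between $y_a$ and $y_b$ is then an isomorphism $\theta\colon W_a\to W_b$ modulo null sets. Translating by $H$, we attach a random space $W_x$ to every vertex of the graph $\Gamma=\Sigma(A/B)$, and a random isomorphism to every edge.

Consider a closed walk in the subgraph $\Sigma(A/Bc)$, starting at $x$, and let $\Theta$ be the composite of the isomorphisms along it. The $G_{Bc}$-translates of $y_a$ and $y_b$ give an element $y_{x'}\in W_{x'}$ at each vertex $x'$ of this subgraph, and the isomorphisms carry these elements to each other. So $\Theta(y_x)=y_x$. But $\Theta$ is determined by $\cE_S$, where $S\not\ni c$ is the set of points of the walk, and the conditional law of $y_x$ over $\cE_S$ is that of $W_x$. Hence $\Theta$ is almost surely the identity. The same holds in every $H$-translate of $\Sigma(A/Bc)$.

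The complex $\Sigma(\Delta/B)$ is obtained from the connected graph $\Gamma$ by attaching cones over these connected subgraphs. By Lemma~\ref{simply} and van Kampen's theorem, their closed walks normally generate $\pi_1(\Gamma)$. So almost surely the composite along every closed walk of $\Gamma$ is the identity.

Now, given $\Omega$, sample $\eta_x$ from $W_x$ at one vertex and transport it to all the others. The conditional law of $(\eta_x)_x$ does not depend on the starting vertex. We therefore obtain an $H$-system $\Omega'$ extending $\Omega$, with $\eta_a\in\F'_{Ba}$ and $\eta_b\in\F'_{Bb}$. The triple $(Y,\eta_a,\eta_b)$ has the law of $(Y,y_a,y_b)$, so $Y\in\F'_{Ba}\vee\F'_{Bb}$. By satedness $Y\in\cE_{\partial A}$.
\end{proof}

\subsection{Characters}

From now on $n\ge3$. We begin with a lemma which involves no group action. In it, $y_{\ne i}$ denotes the family $(y_j)_{j\ne i}$.

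\begin{lemma}\label{abelian}
Let $y_1,\dots,y_n$ be independent, where $n\ge3$, and let $Y=\kappa(y_1,\dots,y_n)$ be non-constant. Suppose that for each $i$:
\begin{itemize}
\item[(i)] $Y$ is independent of $y_{\ne i}$;
\item[(ii)] there is a variable $J_i$, which is both a function of $y_{\ne i}$ and a function of $(y_i,Y)$, such that $Y$ is a function of $(y_i,J_i)$.
\end{itemize}
Then there are $\T$-valued functions $\chi,\chi_1,\dots,\chi_n$ such that $\chi(Y)$ is non-constant and equals $\prod_i\chi_i(y_i)$.
\end{lemma}

\begin{proof}
Let $(W,\lambda)$ be the range of $Y$ with its law. Let $y'$ be an independent copy of $y$, and let $Y^i$ be the value of $\kappa$ when $y_i$ is replaced by $y_i'$. By (ii), $Y^i=\beta_i(Y)$ for a map $\beta_i\colon W\to W$ which depends only on $(y_i,y_i')$.

By (i), each of $Y$ and $Y^i$ is independent of $(y_i,y_i')$. So $\beta_i$ is a random automorphism of $(W,\lambda)$, and its inverse is obtained by exchanging $y_i$ and $y_i'$. Also by (i), the conditional law of $Y^i$ given $y$ is $\lambda$.

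For $i\ne j$, replacing both coordinates gives $\beta_i\beta_j(Y)=\beta_j\beta_i(Y)$. As $n\ge3$, the variable $Y$ is independent of $(y_i,y_i',y_j,y_j')$. So $\beta_i$ and $\beta_j$ commute almost surely.

Next we show that the $\beta_i$ all have the same law. Since $Y^1$ and $Y^2$ have the same conditional law given $y$, we can couple $y_1'$ and $y_2'$ so that $Y^1=Y^2$, keeping the laws of $(y,y_1')$ and of $(y,y_2')$. Take $y_3'$ independent of all these variables. Then
\[
\beta_1(Y^3)=\beta_3(Y^1)=\beta_3(Y^2)=\beta_2(Y^3),
\]
and $Y^3$ has conditional law $\lambda$ given $(y,y_1',y_2')$. So $\beta_1=\beta_2$ in this coupling. The same argument applies to any two indices. It follows that two independent copies of $\beta_1$ commute.

For bounded $h=h(y_1,y_1')$, define $T_hf=\E(h\cdot f\circ\beta_1)$ on $L^2(W)$. These operators commute, the family is closed under adjoints, and their common kernel is trivial. Because $\beta_1(w)$ has law $\lambda$ for almost every $w$, we have $\|T_hf\|_\infty\le\|h\|_\infty\|f\|_1$. So they are Hilbert--Schmidt, and they have an orthonormal basis of joint eigenfunctions.

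Let $\chi$ be a non-constant member of this basis. If $\xi\perp\chi$, then $\langle\chi\circ\beta_1,\xi\rangle$ is orthogonal to every $h$. So $\chi$ is almost surely an eigenfunction of $\beta_1$, and hence of every $\beta_i$. In particular $|\chi|=T_1|\chi|=\int|\chi|\,d\lambda$, and so $|\chi|=1$.

Changing the coordinates one at a time now gives
\[
\chi(\kappa(y'))=\chi(\kappa(y))\prod_i\mu_i(y_i,y_i')
\]
for $\T$-valued functions $\mu_i$. Fixing a typical value of $y$ completes the proof.
\end{proof}

We return to $\Omega$. A subset of $\M\sm B$ is a \textbf{facet} if it has size $n$, and a \textbf{ridge} if it has size $n-1$. For $S$ disjoint from $B$, and for a ridge $\rho$, let
\[
\cS_S=\bigvee_{\tau\subseteq S,\ |\tau|\le n-1}\cE_\tau,\qquad\cN_\rho=\F_{\neg\rho}\vee\cE_\rho,\qquad P_\rho=\E(\cdot\mid\cN_\rho).
\]
Note that $\cS_S\subseteq\cN_\rho$, and that $\cE_\sigma\subseteq\cN_\rho$ if $\sigma\not\supseteq\rho$. The induction hypothesis gives
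\begin{equation}\label{low}
\cE_\tau\ind_{\cE_{\partial\tau}}\F_{\neg\tau}\qquad\text{for }1\le|\tau|\le n-1.
\end{equation}

\begin{lemma}\label{facts}
Let $\cS=\cS_S$.
\begin{itemize}
\item[(a)] If $D\subseteq S$, then $\cE_D\ind_{\cS_D}\cS$.
\item[(b)] If $\sigma\subseteq S$ is a facet containing the ridge $\rho$, then $\cE_\sigma\ind_\cS\cN_\rho$. Consequently the algebras of any $n$ facets of an $(n+1)$-subset of $S$ are conditionally independent over $\cS$. So are the algebras of distinct facets in $S$ through a common ridge.
\item[(c)] For any facets $\sigma,\tau$, the operator $P_\rho$ maps $L^2(\cE_\sigma\vee\cE_\tau\vee\cS)$ into itself.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Adjoin to $\cS_D$ the algebras $\cE_\tau$, for $\tau\subseteq S$ with $\tau\not\subseteq D$ and $|\tau|\le n-1$, in order of size. Neither $D$ nor an earlier set contains $\tau$. So by \eqref{low}, no step changes the conditional expectation of a function in $\cE_D$.

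(b) Apply $(I_{n-1})$ to $\rho\subseteq B\sigma$. Since $\cE_\rho\subseteq\cE_\sigma$, we get $\cE_\sigma\ind_{\cE_{\partial\sigma}}\cN_\rho$, and we have $\cE_{\partial\sigma}\subseteq\cS\subseteq\cN_\rho$. In both of the families mentioned, each facet has a ridge contained in none of the others.

(c) This is Lemma~\ref{commute} with $T=B\rho$.
\end{proof}

\begin{definition}
Let $\Delta'\subseteq S$ be an $H$-translate of $\Delta$. An \textbf{$S$-character} of $\Delta'$ is a family of $\T$-valued functions $\chi_\sigma\in\cE_\sigma\vee\cS_S$, indexed by the facets $\sigma\subseteq\Delta'$, whose product lies in $\cS_S$. We identify two characters if their entries differ by factors in $\cS_S$. The \textbf{trivial} character is the one with all entries in $\cS_S$.
\end{definition}

If two facets $\sigma,\tau$ of $\Delta'$ meet in the ridge $\rho$, then no other facet of $\Delta'$ contains $\rho$. So every character satisfies
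\begin{equation}\label{pair}
\chi_\sigma\chi_\tau\in\cN_\rho .
\end{equation}
By Lemma~\ref{facts}(b), $(\cE_\tau\vee\cS_S)\cap\cN_\rho=\cS_S$. Hence a character is determined by any one of its entries. By Lemma~\ref{facts}(a), a non-trivial character stays non-trivial when $S$ is enlarged.

\begin{lemma}\label{charexists}
If \eqref{goal} fails, then $\Delta$ has a non-trivial $\Delta$-character.
\end{lemma}

\begin{proof}
Put $\cS=\cS_\Delta$, so that $\cS\subseteq\cR_c$. Let $Y$ generate $\cZ_c$, and for $a\in A$ let $y_a$ generate $\cE_{\Delta\sm a}$. Then $Y$ is a function of the $y_a$. We check the hypotheses of Lemma~\ref{abelian} conditionally on $\cS$. The independence of the $y_a$, and condition (i), follow from Lemma~\ref{facts}(b).

For (ii), fix $a$ and let $\rho=A\sm a$. Let $f$ be a bounded function in $\cS\vee\sigma(Y,y_a)$. By Lemma~\ref{facts}(b),
\[
P_\rho f=\E(f\mid\cS,y_{\ne a})\in\cR_c .
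\]
By Lemma~\ref{facts}(c), $P_\rho f$ also lies in $\cE_A\vee\cE_{\Delta\sm a}\vee\cS$. By Lemma~\ref{kan}(a), the intersection of this algebra with $\cR_c$ is $\cS\vee\sigma(Y,y_a)$.

So $\cS\vee\sigma(Y,y_a)$ and $\cS\vee\sigma(y_{\ne a})$ are conditionally independent over their intersection. Let $J_a$ generate the intersection. Given $(J_a,y_a)$, the variable $Y$ is both a function of $y_{\neq a}$ and independent of it. Hence $Y$ is a function of $(J_a,y_a)$.

If \eqref{goal} fails, then $Y\notin\cS$ by Lemma~\ref{facts}(a). So the conditional law of $Y$ is not a point mass on a set of positive measure. Apply Lemma~\ref{abelian} on that set, choosing the functions measurably by the Jankov--von Neumann theorem, and take them to be $1$ elsewhere. The functions $\overline{\chi(Y)}$ and $\chi_a(y_a)$ form a non-trivial character.
\end{proof}

\begin{lemma}\label{transport}
Let $\Delta',\Delta''\subseteq S$ be distinct translates of $\Delta$ by elements of $H$ which agree on all but one point of $\Delta$, and let $\sigma$ be their common facet. For every $S$-character of $\Delta'$ there is a unique $S$-character of $\Delta''$ with the same entry at $\sigma$.
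\end{lemma}

\begin{proof}
Put $\cS=\cS_S$. Let $\cR'$ and $\cR''$ be generated by the algebras of the facets other than $\sigma$ in $\Delta'$ and in $\Delta''$. An element of $G_{B\sigma}$ carries $\Delta'$ to $\Delta''$ and acts trivially on $\cE_\sigma$. So $\cZ:=\cE_\sigma\cap\cR'$ equals $\cE_\sigma\cap\cR''$.

Lemmas~\ref{kan}(a) and \ref{facts}(a) give $\cE_\sigma\ind_\cZ\cR'\vee\cS$. As $\chi_\sigma$ lies both in $\cE_\sigma\vee\cS$ and in $\cR'\vee\cS$, it follows that
\begin{equation}\label{inR}
\chi_\sigma\in\cZ\vee\cS\subseteq\cR''\vee\cS .
\end{equation}

Fix a ridge $\rho\subseteq\sigma$, and let $\tau'\subseteq\Delta'$ and $\tau''\subseteq\Delta''$ be the other facets through $\rho$. For $g\in L^\infty(\cE_{\tau''})$, equation \eqref{pair} gives
\[
\psi_g:=\overline{\chi_\sigma}\,P_\rho(g\chi_\sigma)=\chi_{\tau'}\,P_\rho(g\overline{\chi_{\tau'}}).
\]
By Lemma~\ref{facts}(c), the first expression lies in $\cE_\sigma\vee\cE_{\tau''}\vee\cS$ and the second in $\cE_{\tau'}\vee\cE_{\tau''}\vee\cS$. The three facets are conditionally independent over $\cS$, so $\psi_g\in\cE_{\tau''}\vee\cS$. Moreover $\chi_\sigma\psi_g\in\cN_\rho$. Hence $|\psi_g|\in\cN_\rho$, and so $|\psi_g|\in\cS$.

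Let $g$ run through a sequence that is dense in $L^2(\cE_{\tau''})$, and let $E\in\cS$ be the event that all the $\psi_g$ vanish. Then $1_E\chi_\sigma$ is orthogonal to $L^2(\cE_{\tau''}\vee\cN_\rho)$. By \eqref{inR} it belongs to this space, so $E$ is null. Put $\chi_{\tau''}=\psi_g/|\psi_g|$, using the first $g$ for which $\psi_g\ne0$. Then $\chi_{\tau''}\in\cE_{\tau''}\vee\cS$ and $\chi_\sigma\chi_{\tau''}\in\cN_\rho$.

Do this for every ridge of $\sigma$, and let $\Phi=\chi_\sigma\prod_{\tau''}\chi_{\tau''}$. Then $\Phi\in\cR''\vee\cS$, and $P_\rho\Phi=\Phi$ for every ridge $\rho\subseteq\sigma$. By Lemma~\ref{facts}(b), $P_\rho$ acts on $L^2(\cR''\vee\cS)$ by integrating out the facet $\tau''$ through $\rho$, conditionally on $\cS$. Applying all the $P_\rho$ in turn shows that $\Phi\in\cS$. Uniqueness was noted above.
\end{proof}

An entry $\chi_{\Delta\sm a}$ of a character may still depend on the point $a$ through $\cS_S$. The next lemma removes this dependence.

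\begin{lemma}\label{local}
If \eqref{goal} fails, then there are a set $C$ disjoint from $AB$ and $\T$-valued functions $\chi_a\in\cE_{(A\sm a)C}$, for $a\in A$, such that $u=\prod_a\chi_a$ lies in $\cE_A\vee\cS_{AC}$ but not in $\cS_{AC}$.
\end{lemma}

\begin{proof}
Go through the points $v\in\Delta$ in turn. By Lemma~\ref{supports}(c), choose $v^*\ne v$ conjugate to $v$ over $B$, the other points of $\Delta$, and the starred points already chosen. Let $Q$ be the set of all $2(n+1)$ points. Each set obtained from $\Delta$ by starring some points is an $H$-translate of $\Delta$. These sets form the vertices of a cube, and Lemma~\ref{transport} transports $Q$-characters bijectively along its edges, preserving triviality.

Transport around a square of the cube is the identity. To see this, note that the four sets share a ridge $\rho$. Let $\sigma_1,\dots,\sigma_4$ be the facets crossed, in order, and let $\chi_{\sigma_4}$ and $\widetilde\chi_{\sigma_4}$ be the initial and final entries at $\sigma_4$. By \eqref{pair}, the products
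\[
\chi_{\sigma_4}\chi_{\sigma_1},\quad\chi_{\sigma_1}\chi_{\sigma_2},\quad\chi_{\sigma_2}\chi_{\sigma_3},\quad\chi_{\sigma_3}\widetilde\chi_{\sigma_4}
\]
lie in $\cN_\rho$. So $\chi_{\sigma_4}/\widetilde\chi_{\sigma_4}$ lies in $\cN_\rho$, and hence in $\cS_Q$. Thus transport between two vertices of the cube does not depend on the path.

By Lemma~\ref{charexists}, the fully starred set $\Delta^*$ has a non-trivial $\Delta^*$-character. Transport it to $\Delta$. Given $a\in A$, use a path which unstars $a$ last. All earlier steps can be made with $(Q\sm a)$-characters, and the last step keeps the entry at $\Delta\sm a$. So this entry has a representative $\chi_a\in\cE_{Q\sm a}$.

Take $C=Q\sm A$. If $\chi_A$ is the entry at $A$, then $u\chi_A\in\cS_Q$ and $\chi_A\notin\cS_Q$.
\end{proof}

\subsection{Completing the Induction}

\begin{proposition}\label{three}
Equation \eqref{goal} holds if $n\ge3$.
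\end{proposition}

\begin{proof}
Suppose not, and take $C$, $\chi_a$ and $u$ from Lemma~\ref{local}. We first replace $C$ by a virtual copy, on which all of $H$ acts trivially.

For $\tau\subseteq A$, let $Y_\tau$ generate $\cE_\tau$. For $\emptyset\ne\gamma\subseteq C$ with $|\tau|+|\gamma|\le n-1$, let $t_{\tau,\gamma}$ generate $\cE_{\tau\gamma}$. Write $t$ for the family of all $t_{\tau,\gamma}$. Then $u=U(Y_A,t)$ for a Borel $\T$-valued function $U$. Let $k_{\tau,\gamma}$ be the conditional law of $t_{\tau,\gamma}$ given $Y_\tau$ and the $t_{\tau',\gamma'}$ with $\tau'\gamma'\subsetneq\tau\gamma$. These variables generate $\cE_{\partial(\tau\gamma)}$.

For a simplex $s=g|_\tau$ of $\Sigma(A/B)$, put $Y_s=gY_\tau$. Adjoin to $\Omega$ new variables $t'_{s,\gamma}$, by recursion on $|s|+|\gamma|$. Each is sampled with fresh independent randomness from $k_{\tau,\gamma}$, applied to $Y_s$ and the previously sampled variables on the faces of $s$. This gives an $H$-system extending $\Omega$, in which $t'_{s,\gamma}$ is invariant under the stabilizer of $s$. For a top simplex $\sigma$ of $\Sigma(A/B)$, define
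\[
e(\sigma)=U\big(Y_\sigma,(t'_{s,\gamma})_{s\subseteq\sigma}\big)\in\T .
\]

Let $z$ be a box in $\Sigma(A/BC)$, with set of points $S$. Its faces also carry the true variables $t_{s,\gamma}$, which are the $G_{BC}$-translates of the $t_{\tau,\gamma}$. The points of $z$ are distinct. So when the sets $(\operatorname{im}s)\cup\gamma$ are listed by size, none of them is contained in $S$ or in an earlier one. By \eqref{low}, the true variables and the new ones therefore have the same joint law with $\cE_S$. For the same reason $(Y_A,t)$ has the law of $(Y_A,t')$, where $t'$ is the family of new variables on the faces of $A$.

The alternating product over $z$ of the $G_{BC}$-translates of $u$ is $1$, since each translate of each $\chi_a$ occurs twice, with opposite exponents. Hence $e(z)=1$ almost surely. By $H$-invariance and Lemma~\ref{boxes}, $e$ is almost surely trivial on every top cycle of $\Sigma(A/B)$.

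As $\T$ is divisible, $e=\delta x$ for some $\T$-valued $(n-2)$-cochain $x$. The solutions $x$ form a coset of a compact group. Sample one according to Haar measure. We obtain a further $H$-system $\Omega'$, in which $x(s)$ is invariant under the stabilizer of $s$.

Let $\cE'=\bigvee_{a\in A}\F'_{B(A\sm a)}$. Then $e(A)=(\delta x)(A)\in\cE'$, and also $t'\in\cE'$. By satedness $\cE_A\ind_{\cE_{\partial A}}\cE'$. So $e(A)=U(Y_A,t')$ lies in $\cE_{\partial A}\vee\sigma(t')$. But then $u=U(Y_A,t)$ lies in $\cE_{\partial A}\vee\sigma(t)=\cS_{AC}$, which is a contradiction.
\end{proof}

Propositions~\ref{two} and \ref{three} complete the induction, and we have proved the following.

\begin{theorem}\label{independence}
If $\M$ is dissociated and homologically free, then every sated $G$-system satisfies $(I_n)$ for all $n\ge1$.
\end{theorem}

\section{Representations}\label{sec:rep}

We can now prove the characterization, after which we test it on particular structures.

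\subsection{Representability and Homologically Free Structures}

\begin{proposition}\label{suff}
If $\M$ is dissociated and homologically free, then every $\Aut(\M)$-invariant measure is representable.
\end{proposition}

\begin{proof}
Let $X$ be an invariant array. Pass to a sated extension of its system, and let $Y$ be a generating array of that extension. Each $X_{\bar a}$ is a Borel function of $Y_{\bar a}$, and the function depends only on the orbit of $\bar a$. So it suffices to represent $Y$.

By Theorem~\ref{independence}, for $A\neq\emptyset$ the algebra $\F_A$ is conditionally independent of $\F_{\neg A}$ over $\bigvee_{a\in A}\F_{A\sm a}$. Thus $Y$ can be sampled one finite set at a time, by recursion on size, using only the values on proper subsets.

Split each $\zeta_{\{m\}}$ into two independent uniform variables. Use the first ones to order $\M$, and the second ones in place of the $\zeta_{\{m\}}$ below. Given $A$, let $\bar a$ be its increasing enumeration. Use $\zeta_A$ to sample $Y_{\bar a}$ from its conditional law given the entries on the proper subsets of $A$. The entries at the other enumerations of $A$ are Borel functions of $Y_{\bar a}$. All these rules can be chosen to depend only on the orbit of $\bar a$.

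Conditionally on the order, the result has the law of $Y$. Its entry at any tuple is computed from the orbit of that tuple and the $\zeta_\tau$ with $\tau$ contained in it.
\end{proof}

\begin{proposition}\label{nec}
If every $\Aut(\M)$-invariant measure is representable, then $\M$ is dissociated and homologically free.
\end{proposition}

\begin{proof}
Let $\cD_A=\sigma(\zeta_\tau\colon\tau\subseteq A)$. By representing a generating array, we can embed any $G$-system $\Omega$ in the system generated by $\zeta$ in such a way that $\F_A\subseteq\cD_A$ for all $A$.

Let $f\in L^2(\F_C)$ be orthogonal to $L^2(\F_{C\cap D})$. Then $f$ is in the closed span of the functions $g\eta-\eta$ with $g\in G_{C\cap D}$ and $\eta\in L^2(\Omega)$. So $f$ is orthogonal to $L^2(\cD_{C\cap D})$. Hence $\E(f\mid\cD_D)=\E(f\mid\cD_{C\cap D})=0$, and $f$ is orthogonal to $L^2(\F_D)$. This proves dissociation.

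We treat $\Sigma=\Sigma(Ac/B)$ by induction on $n=|A|$, the case $n=0$ being trivial. By induction and Lemma~\ref{links}(a), it is enough to show that every top cycle $z$ of $\Sigma(A/B)$ bounds in $\Sigma$.

Let $e$ be Haar distributed on the compact group of $\T$-valued $(n-1)$-cocycles of $\Sigma$. It generates a $G_B$-system, which embeds in a $G$-system by Lemma~\ref{coind}. So we may assume that $e(\sigma)$ is an equivariant function of the $\zeta_\tau$ with $\tau\subseteq B\cup\operatorname{im}\sigma$.

The cocycle identity on $Ac$ reads
\[
e(A)=\prod_{a\in A}e(Ac\sm a)^{\pm1}.
\]
The left side does not involve the $\zeta_\tau$ with $c\in\tau$. Fixing typical values of these gives $e(A)=\prod_a\psi_a^{\pm1}$ with $\psi_a\in\cD_{B(A\sm a)}$. The $G_B$-translates of the $\psi_a$ then exhibit $e$ as a coboundary on $\Sigma(A/B)$. So $e(z)=1$ almost surely.

If $z$ did not bound in $\Sigma$, then $e\mapsto e(z)$ would be a non-trivial character of the group of cocycles, and this would be impossible.
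\end{proof}

\begin{theorem}\label{main}
For a countable structure $\M$ the following are equivalent.
\begin{itemize}
\item[(a)] Every $\Aut(\M)$-invariant measure is representable.
\item[(b)] $\M$ is dissociated and homologically free.
\end{itemize}
If $\M$ is $\omega$-categorical, then they are also equivalent to the following.
\begin{itemize}
\item[(c)] $\M$ is homologically free.
\end{itemize}
\end{theorem}

\begin{proof}
Combine Propositions~\ref{suff} and \ref{nec} with Lemma~\ref{supports}(b) and (d).
\end{proof}

\subsection{Examples}

Free structures satisfy (b), since they satisfy (a) by \cite{Ack15}. The next corollary gives many others.

\begin{corollary}\label{examples}
Every $\Aut(\M)$-invariant measure is representable in each of the following cases.
\begin{itemize}
\item[(a)] $\M$ is the Fra\"{\i}ss\'e limit of a free amalgamation class in a countable relational language.
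\item[(b)] $\M$ is $\omega$-categorical, has least supports, and has a stationary independence relation in the sense of \cite{TZ13}.
\item[(c)] $\M$ is $\omega$-categorical, has least supports, and $\Aut(\M)$ is extremely amenable.
\item[(d)] $\M$ is the rational Urysohn space or the rational Urysohn sphere.
\end{itemize}
\end{corollary}

\begin{proof}
The structure is dissociated by Lemma~\ref{freediss} in case (a), by Lemma~\ref{supports}(d) in cases (b) and (c), and by \cite[\S4]{BJJ24} in case (d). In particular it has least supports. By Proposition~\ref{nonsplit} it remains to find, given $B$, $S$ and $\bar w$, a conjugate of $\bar w$ over $B$ which is non-splitting on $S$.

In case (a), amalgamate $\bar w$ freely with $S$ over $B$. In case (b), take $\bar w$ independent from $S$ over $B$, and use invariance, monotonicity and stationarity.

In case (c), the open subgroup $G_B$ is extremely amenable \cite{BPT13}. So it fixes a point in the compact space of types over $\M$ which extend the type of $\bar w$ over $B$. Realize the restriction of this type to $BS$.

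In case (d), if $B\ne\emptyset$, put $d(w_i,s)=\min_{b\in B}(d(w_i,b)+d(b,s))$, truncated at $1$ for the sphere. If $B=\emptyset$, give all these distances one sufficiently large value.
\end{proof}

Case (a) includes the generic $K_r$-free graphs and the generic tetrahedron-free $3$-hypergraph. The generic partial order has least supports \cite{BKL14} and falls under (b). By \cite{KPT05}, case (c) covers the $\omega$-categorical limits of ordered Ramsey classes with least supports, and in particular $(\Q,<)$.

\begin{corollary}\label{exch}
Suppose that $\M$ is dissociated and homologically free, and that $\Aut(\M)$ is $k$-transitive. Then every invariant array indexed by tuples of length at most $k$ is exchangeable.
\end{corollary}

\begin{proof}
In a representation there is only one function $f_p$ for each length up to $k$.
\end{proof}

Finally we show that neither condition in Theorem~\ref{main}(b) implies the other.

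\begin{example}
The following two $\omega$-categorical structures are $2$-transitive, and the stabilizer of a point acts on the remaining points as the automorphism group of $(\Q,<)$ or of the Rado graph. So they have least supports and are dissociated. Neither is homologically free, and so each carries an invariant measure which is not representable.

First, let $\M$ be $\Q/\Z$ with its circular order, and let $\Delta$ be a positively oriented triple, with colors $0,1,2$. To an edge of $\Sigma(\Delta/\emptyset)$ from a point $x$ of color $i$ to a point $y$ of color $i+1$ modulo $3$, assign the length of the positive arc from $x$ to $y$, minus $1/3$. This is a real cocycle. It takes the value $-1$ on the cycle $0,\frac14,\frac12,\frac34$ colored $0,1,0,1$. So $\tH_1\ne0$.

Second, let $\M$ be the generic two-graph, whose ternary relation holds of the triples spanning an odd number of edges of the Rado graph. Let $\Delta$ be a triple spanning an even number. The edge indicator of the Rado graph is a $\Z/2\Z$-valued cocycle on $\Sigma(\Delta/\emptyset)$, and it is non-zero on a $4$-cycle containing exactly one edge of the Rado graph. So again $\tH_1\ne0$. This accounts for the non-exchangeable graph expansion found in \cite{BJM24}.
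\end{example}

\begin{example}
Let $\M$ be the Fra\"{\i}ss\'e limit of the finite linearly independent sets of unit vectors with rational inner products. The centered Gaussian process with covariance $\langle x,y\rangle$ is invariant. Averaging along an orthonormal sequence gives $\E(X_x\mid\F_\emptyset)=0$, so dissociation would force distinct entries to be uncorrelated. Thus $\M$ is not dissociated. Gaussian counterexamples to de Finetti's theorem of this kind are due to Jahel and Perruchaud; see \cite[\S1]{Tsa24}.

However, $\M$ is homologically free. For non-splitting extensions, make the components of $\bar w$ orthogonal to the span of $B$ also orthogonal to $S$.

For least supports, consider $\Sigma(\{a,b\}/B)$, and measure angles after projecting orthogonally to $B$. Let $\theta\in(0,\pi)$ be the angle between $a$ and $b$. Two vertices of color $a$ at an angle less than $\min(\theta,\pi-\theta)$ have a common neighbor. Any two vertices of color $a$ are joined by a chain of such steps: subdivide the arc between them, tilt the intermediate vectors slightly in new orthogonal directions, and approximate the new inner products by rationals. So the graph is connected, and Proposition~\ref{nonsplit} applies.
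\end{example}

\end{document}
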